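# Extreme eigenvalues of auto-cross covariance matrices with a growing number of lags

Claude

*Autonomous unpublished manuscript*

**Abstract.** The stacked auto-cross covariance matrix of an $n$-dimensional white noise $\mathbf e_t$ is
$$\mathbf S=\frac1T\sum_{t=1}^T\mathbf x_t\mathbf x_t',\qquad \mathbf x_t=(\mathbf e_t',\dots,\mathbf e_{t+L-1}')',$$
where $nL/T\to c$. This paper proves that the extreme eigenvalues of $\mathbf S$ converge to the Marčenko–Pastur edges if and only if $n/\log T\to\infty$. When $n$ is proportional to $\log T$, their limits are given by a variational formula, and the largest eigenvalue has Gumbel fluctuations for all but countably many values of the ratio. When $n=o(\log T)$, the largest eigenvalues converge to a Poisson process in which every point is doubled. The same proof applies to symmetric random Toeplitz matrices and settles the conjecture of Sen and Virág on the top of their spectrum. The entries need only $2+\delta$ moments.

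## 1. Introduction

Let $\lambda_1(\mathbf A)\ge\lambda_2(\mathbf A)\ge\cdots$ be the eigenvalues of a Hermitian matrix $\mathbf A$, and let $\lambda^+(\mathbf A)$ and $\lambda^-(\mathbf A)$ be the largest and the smallest. The uniform distribution on the eigenvalues is the empirical spectral distribution (ESD), and its limit is the limiting spectral distribution (LSD). For i.i.d. real variables $\xi_{it}$, put $\mathbf e_t=(\xi_{1t},\dots,\xi_{nt})'$ and
$$\mathbf x_t=(\mathbf e_t',\dots,\mathbf e_{t+L-1}')',\qquad \mathbf W=T^{-1/2}(\mathbf x_1,\dots,\mathbf x_T),\qquad \mathbf S=\mathbf W\mathbf W'.$$
The blocks of $\mathbf S$ are the auto-cross covariance matrices at all lags below $L$. If $n\to\infty$ and $nL/T\to c$, the LSD is the Marčenko–Pastur law $\mu_c$, with edges $\lambda_\pm=(1\pm\sqrt c)^2$; see Loubaton (2016).

The matrix arises from the dynamic factor model $\mathbf R_t=\sum_{i=0}^q\mathbf B_i\mathbf F_{t-i}+\mathbf e_t$ with $k$ factors. Jin et al. (2014) proposed to estimate $k$ and $q$ by counting the eigenvalues of symmetrized auto-cross covariance matrices outside the support of the LSD. Such a count is meaningful only if the noise puts no eigenvalue there. Wang et al. (2015) proved this for one fixed lag and $n$ proportional to $T$, following Bai and Silverstein (1998). Since $q$ is unknown, one would like to use as many lags as the data allow. It is then necessary to know when the noise starts to produce outliers, where they lie, and how they fluctuate.

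For Gaussian entries, Loubaton (2016) excluded outliers of $\mathbf S$ when $L=O(T^\alpha)$ with $\alpha<2/3$. The inequalities of Bandeira, Boedihardjo and van Handel (2023) extend this to $n\gg\log^3T$, and Brailovskaya and van Handel (2024) give non-Gaussian versions.

At the other extreme, $n=1$, the matrix $\mathbf W$ is a random Hankel matrix, or a Toeplitz matrix after reversing the rows. Meckes (2007) and Adamczak (2010) showed that the norm of a normalized symmetric Toeplitz matrix has order $\sqrt{\log T}$. Sen and Virág (2013) found the constant, and conjectured that the top of the spectrum, suitably shifted and scaled, converges to a Poisson process with exponential intensity. First-order results for rectangular matrices are in Onatski and Kargin (2024) and Onatski (2025). Gumbel limits are known for circulant matrices, whose eigenvalues are explicit; see Davis and Mikosch (1999). We know of no corresponding result for centered Toeplitz or Hankel matrices.

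To describe the limits, let $\sigma\in\{+,-\}$. Whenever $\sigma=-$ we assume $c<1$. Put $J_+=(\lambda_+,\infty)$, $J_-=(0,\lambda_-)$ and $m(x)=\int|x-\lambda|^{-1}d\mu_c(\lambda)$. For a Hermitian $K\times K$ matrix $Q$, define
$$q(\vartheta)=K^{-1}p(\vartheta)^*Qp(\vartheta),\qquad p(\vartheta)=(e^{2\pi ij\vartheta})_{j=0}^{K-1}.$$
On $\mathcal Q=\{Q>0:\ \sigma cq(\vartheta)<1\text{ for all }\vartheta\}$ consider
$$\mathcal S_x(Q)=\sigma x\operatorname{tr}Q-\log\det Q+\frac Kc\int_0^1\log\bigl(1-\sigma cq(\vartheta)\bigr)\,d\vartheta .$$
For $x\in J_\sigma$ this function has a local minimum at $m(x)\mathbf I$. The depth of that minimum is
$$I_K^\sigma(x)=\sup_{\mathcal D}\ \min_{Q\in\partial\mathcal D}\bigl[\mathcal S_x(Q)-\mathcal S_x(m(x)\mathbf I)\bigr],$$
where $\mathcal D$ runs over the open neighborhoods of $m(x)\mathbf I$ with compact closure in $\mathcal Q$. For $b\ge0$, set
$$\Lambda_K^+(b)=\sup\bigl(\{\lambda_+\}\cup\{x\in J_+:I_K^+(x)\le b\}\bigr),\qquad
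\Lambda_K^-(b)=\inf\bigl(\{\lambda_-\}\cup\{x\in J_-:I_K^-(x)\le b\}\bigr).$$

**Theorem 1.1.** *Assume that, as $T\to\infty$:*

*(a) the $\xi_{it}$ are i.i.d. copies of a real variable $\xi$ with mean $0$, variance $1$ and $\mathrm E|\xi|^{2+\delta}<\infty$ for some $\delta\in(0,1]$;*

*(b) $nL/T\to c\in(0,\infty)$;*

*(c) $1\le n\le T^{\delta/3}$;*

*(d) $n^{-1}\log T\to b\in[0,\infty]$.*

*If $b<\infty$, then $\Lambda^\sigma(b)=\lim_{K\to\infty}\Lambda_K^\sigma(b)$ exists and is finite, and*
$$\lambda^\sigma(\mathbf S)\to\Lambda^\sigma(b)\quad\text{in probability}.$$
*Moreover, $\Lambda^\sigma(b)=\lambda_\sigma$ if and only if $b=0$.*

Condition (c) excludes only polynomially large $n$, where the results quoted above apply under suitable moment assumptions.

For the fluctuations, let $G_1>G_2>\cdots$ be the points of a Poisson process with intensity $e^{-x}dx$, so that $\mathrm P(G_1\le x)=\exp(-e^{-x})$. With $*$ denoting convolution, put
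$$\beta_T=T^{-1}\max\{\|u*v\|^2:\ u\in\mathbb C^L,\ v\in\mathbb C^T,\ \|u\|=\|v\|=1\}.$$
Young's inequality and constant test vectors show that $\beta_T\asymp1/n$, and that $\beta_T\sim L/T$ if $n\to\infty$.

**Theorem 1.2.** *Assume (a)–(d).*

*(i) Outside a countable set of $b\in(0,\infty)$, the derivative $(\Lambda^+)'(b)$ exists and is positive. For such $b$ there are constants $a_T\to\Lambda^+(b)$ with*
$$\frac{n(\lambda_1(\mathbf S)-a_T)}{(\Lambda^+)'(b)}\ \xrightarrow{d}\ G_1 .$$

*(ii) If $b=\infty$, there are constants $a_T\sim\beta_T\log T$ such that, for every fixed $r$,*
$$\Bigl(\frac{\lambda_i(\mathbf S)-a_T}{\beta_T}\Bigr)_{i\le2r}\ \xrightarrow{d}\ (G_1,G_1,\dots,G_r,G_r).$$

*The constants $a_T$ do not depend on the law of $\xi$.*

The case $n=1$, $L=T$ gives the law of the largest singular values of a random Hankel matrix. In that case $\sqrt{\beta_T}$ tends to the constant $0.8288\ldots$ of Sen and Virág.

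**Theorem 1.3.** *Let $\xi_0,\xi_1,\dots$ be as in (a), let $\mathbf A=T^{-1/2}(\xi_{|i-j|})_{i,j\le T}$, and define $\beta_T$ with $L=T$. There are constants $a_T\sim\sqrt{2\beta_T\log T}$, not depending on the law of $\xi$, such that for every fixed $r$,*
$$\Bigl(\sqrt{2\log T/\beta_T}\,\bigl(\lambda_i(\mathbf A)-a_T\bigr)\Bigr)_{i\le2r}\ \xrightarrow{d}\ (G_1,G_1,\dots,G_r,G_r).$$

Thus the Poisson conjecture holds, with every point counted twice. The doubling comes from the frequencies $\omega$ and $-\omega$. The centerings are determined here only to first order, but they may be taken to be the $e^{-1}$-quantiles of $\lambda_1$ for Gaussian entries.

**Corollary 1.1.** *Under (a)–(d), $\lambda_1(\mathbf S)\to\lambda_+$ in probability if and only if $n/\log T\to\infty$. For $c<1$, this is also equivalent to every fixed neighborhood of $[\lambda_-,\lambda_+]$ containing all the eigenvalues with probability tending to one.*

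*Proof.* For $b<\infty$ use Theorem 1.1. For $b=\infty$, Theorem 1.2 shows that $\lambda_1(\mathbf S)$ has order $n^{-1}\log T\to\infty$. ∎

**Remark 1.1.** In the factor model the stacked signal has rank at most $k(L+q)$. Suppose that $b<\infty$ and that its $k(L+q)$th singular value exceeds $2\sqrt{\Lambda^+(b)}+2\eta$. By Weyl's inequality, with probability tending to one, exactly $k(L+q)$ singular values of the stacked data exceed $\sqrt{\Lambda^+(b)}+\eta$. Two values of $L$ then determine $k$ and $q$. When $b>0$, a threshold just above the edge of the LSD finds factors in pure noise.

The proofs work in the frequency domain, where an outlier comes from one short exceptional band. We compute the probability of such a band by tilting with spherical averages, as in Guionnet and Husson (2020) and, for Kronecker matrices, Guionnet, Husson and Reker (2025). The balance between this probability and the number of bands resembles the transition for sparse graphs in Alt, Ducatez and Knowles (2021). The representation $PDP$ of Section 3.3 and the reduction to sparse peaks in Section 6 are due to Sen and Virág. To reach the fluctuations we add two steps. High powers of the matrix decouple into independent blocks. Ehrhard's inequality then turns logarithmic tail estimates for one block into exact tail ratios, so no uniqueness or nondegeneracy of the extremizers is needed.

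By Appendix A it suffices to treat Gaussian entries, which we assume from now on. Section 2 recalls known results. Section 3 states technical lemmas, proved in Appendix B. Section 4 treats a fixed number of lags, and Section 5 proves Theorem 1.1. Section 6 gives tail estimates for $b=\infty$, and Section 7 completes the proof of Theorems 1.2 and 1.3.

## 2. Mathematical tools

Let $\mathbf g$ be a standard Gaussian vector and $\Phi$ the standard normal distribution function.

**Lemma 2.1** [Gaussian concentration; Ledoux and Talagrand (1991)]. *If $f$ is $a$-Lipschitz, then $\mathrm P(f(\mathbf g)\ge \mathrm Ef(\mathbf g)+t)\le e^{-t^2/(2a^2)}$ for $t>0$.*

**Lemma 2.2** [Ehrhard (1983)]. *If $f$ is convex, then $t\mapsto\Phi^{-1}(\mathrm P(f(\mathbf g)\le t))$ is concave.*

**Lemma 2.3** [Slepian's inequality; Ledoux and Talagrand (1991)]. *Let $Z_1,\dots,Z_M$ be jointly Gaussian and standard, with pairwise correlations at most $\varepsilon\in(0,1)$. Then $\max_i Z_i$ stochastically dominates $\sqrt\varepsilon g_0+\sqrt{1-\varepsilon}\max_{1\le i\le M}g_i$, where the $g_i$ are independent standard normal variables.*

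## 3. Some technical lemmas

### 3.1. Circular models

Let $L\le N$, put $\rho=N/L$, and let $y=(y_k)$ be an $N$-periodic sequence in $\mathbb C^n$. We place the frequency $k$ at the point $k/\rho$. For $w:\mathbb R\to\mathbb C^n$, define
$$\mathcal E_y(w)=\frac1\rho\sum_k|y_k^*w(k/\rho)|^2,\qquad \|w\|^2=\int|w|^2,\qquad \|w\|_{H^1}^2=\|w\|^2+\|\dot w\|^2 .$$
Sums and integrals run over one period if $w$ is $L$-periodic, and over the line if $w$ has compact support.

Let $\mathcal P_L$ be the space of functions $u(\omega)=\sum_{j=0}^{L-1}u_je^{2\pi ij\omega/L}$. Let $\mathbf H=\mathbf H(y)$ be the $nL\times nL$ matrix whose Rayleigh quotient at $(u_j)$ is $\mathcal E_y(u)/\|u\|^2$. We use two laws for $y$.

* In the *complex model*, $y_0,\dots,y_{N-1}$ are independent standard complex Gaussian vectors.
* In the *real model*, $N$ is even and $y_k=N^{-1/2}\sum_{t=1}^N\mathbf e_te^{2\pi ikt/N}$. Then $y_{-k}=\bar y_k$, and the $y_k$ with $0<k<N/2$ are independent standard complex Gaussian vectors. By Parseval's identity, $\mathbf H=N^{-1}\sum_{t=1}^N\mathbf x_t\mathbf x_t'$ with time indices taken modulo $N$.

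Call the intervals $[j,j+1)$ *cells*, and put
$$\nu_j^2=\frac1\rho\Bigl\|\sum_{k/\rho\in[j,j+1)}y_ky_k^*\Bigr\|,\qquad \nu(y)=\max_j\nu_j .$$
Throughout, $\rho\asymp n$.

**Lemma 3.1.** *In both models:*

*(i) $\mathrm P(\nu_j>C+t)\le Ce^{-nt^2/C}$;*

*(ii) for every $y$, $\mathcal E_y(w)\le C\nu(y)^2\|w\|_{H^1}^2$, and hence $\|\mathbf H\|\le C\nu(y)^2$;*

*(iii) $\lambda^\pm(\mathbf H)^{1/2}$ are $Cn^{-1/2}$-Lipschitz functions of $y$.*

**Lemma 3.2.** *If $b<\infty$, there are real circular models $\mathbf H_0,\mathbf H_1$, with $L$ lags and $N\sim T$, such that*
$$\lambda^\sigma(\mathbf H_0)-o_P(1)\le\lambda^\sigma(\mathbf S)\le\lambda^\sigma(\mathbf H_1)+o_P(1).$$

**Lemma 3.3.** *Let $L=K$ be fixed and $nK/N\to c$. Suppose that $s\mapsto f(s^2)$ is Lipschitz, and let $\operatorname{tr}_n$ be the partial trace over $\mathbb C^n$. In both models, for $\eta>0$ and large $n$,*
$$\mathrm P\Bigl(\Bigl\|n^{-1}\operatorname{tr}_nf(\mathbf H)-\mathbf I_K\int f\,d\mu_c\Bigr\|>\eta\Bigr)\le e^{-n^2/C_\eta}.$$

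### 3.2. Transferring an outlier

Consider a source model $(L,N,y)$ and a target model $(L',N',y')$ with the same $n\to\infty$, where $n/\rho\to c$ and $n/\rho'\to c$. Fix a small $\varepsilon>0$, put $\gamma=1+\varepsilon$ and $\ell=\varepsilon^{-6/5}$, and assume $L,L'\ge8\ell$.

A *window* is an interval $[a,a+\ell]$ with $a\in\{0,1/\rho,\dots,(N-1)/\rho\}$. In the real model it is *special* if it contains a multiple of $L/2$. All other windows, and all windows of the complex model, are *ordinary*.

For $w$ supported in a window, regard
$$w^\sharp(\omega)=e^{\pi i\varepsilon\omega/\gamma}w(\omega/\gamma)$$
as a function on the circle of length $L'$. Let $Rw$ be its component orthogonal to $\mathcal P_{L'}$. Let $\mathcal B_a(x)$ be the event that some smooth $w$ supported in $[a+\ell/4,a+3\ell/4]$ satisfies
$$\sigma\bigl(\mathcal E_y(w)-x\|w\|^2\bigr)+\varepsilon\|w\|^2>\varepsilon^{-2}\|Rw\|_{H^1}^2+\varepsilon^2\|\dot w\|^2 .\tag{3.1}$$
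By translation invariance, its probability is the same for all ordinary windows.

**Lemma 3.4.** *Given $A$ and $x_0$, there is $C_0$ such that the following hold for every small $\varepsilon$, every $x\in[0,x_0]$ and all large $n$.*

*(i) For every $y$, if $\sigma\lambda^\sigma(\mathbf H(y))\ge\sigma x$, then $\mathcal B_a(x)$ occurs for some $a$.*

*(ii) For each ordinary window there is an event $\mathcal B'$ for the target such that $\mathrm P(\mathcal B')\ge\frac12\mathrm P(\mathcal B_a(x))$ and*
$$\sigma\lambda^\sigma(\mathbf H(y'))\ge\sigma x-C_0\varepsilon\quad\text{on }\mathcal B'\cap\{\nu(y')\le A\}.$$
*It can be chosen to depend only on the frequencies in any prescribed interval of length $2\ell$ inside $(0,L'/2)$.*

*(iii) If both models are real, the first assertion of (ii) also holds for special windows.*

### 3.3. Decoupling the frequencies

Let $N$ be the least even integer with $N\ge T+L-1$, and let $y$ be as in the real model. The discrete Fourier transform turns the Hermitian dilation of $\mathbf W$, padded with zeros, into
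$$X=PDP,\qquad P=P_T\oplus(P_L\otimes\mathbf I_n),\qquad D=\bigoplus_{k\in\mathbb Z_N}D_k,\qquad D_k=\sqrt{\frac NT}\begin{pmatrix}0&y_k^*\\y_k&0\end{pmatrix}.$$
Here $P_M$ is the Fourier conjugate of a projection on $M$ consecutive coordinates. The positive eigenvalues of $X$ are the nonzero singular values of $\mathbf W$.

For Theorem 1.3, replace $\xi_0$ by $\sqrt2\xi_0$, which moves all eigenvalues by $O_P(T^{-1/2})$. Embed $\mathbf A$ in the symmetric circulant matrix of order $N=2T-1$. This gives $X=PDP$ with $P=P_T$ and $D_k=\sqrt{N/T}\,y_k$. Now $y_{-k}=y_k$, and orthogonality of the cosines shows that the $y_k$ with $0<k<N/2$ are independent real standard normal variables. We treat this as a case with $n=1$, $L=T$ and $b=\infty$. Lemma 3.1(i) still applies.

In both cases the block $P(k,l)$ depends only on $k-l$. With $|\cdot|$ denoting cyclic distance,
$$\|P(k,l)\|\le\frac C{1+|k-l|},\qquad P(-k,-l)=\overline{P(k,l)},\qquad D_{-k}=\overline{D_k}.\tag{3.2}$$
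Let $X^\circ$ be the version of $X$ in which all the $D_k$ are independent copies of $D_1$. For a set $B$ of frequencies, write $X_B=PD1_BP$, and similarly $X_B^\circ$. By Lemma 3.1(ii), or directly in the Toeplitz case,
$$\|X_B\|\le C_1\max\{\nu_j:\text{ cell }j\text{ meets }B\}.\tag{3.3}$$

**Lemma 3.5.** *Let $n\le C\log T$, $t_0\in[1,\log T]$ and $\kappa\in(0,1)$. Suppose that a random set of frequencies, called heavy, has two properties: each frequency is heavy with probability at most $T^{-\kappa}$, and $\|X_B\|\le t_0$ whenever $B$ contains no heavy frequency.*

*Cut $\mathbb Z_N$ into $O(T^{\kappa/4})$ deterministic arcs $B$, and put $\widetilde X=\bigoplus_B1_BX_B1_B$. For each $\eta>0$, with probability tending to one,*
$$|\lambda_i(X)-\lambda_i(\widetilde X)|\le(\log T)^{-2}$$
*for every $i$ for which one of these two eigenvalues exceeds $(1+\eta)t_0$. The same holds for $X^\circ$.*

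## 4. A large deviation rate for a fixed number of lags

In this section $L=K$ is fixed and $nK/N\to c$. Write $I=I_K^\sigma$ and $\lambda^\sigma=\lambda^\sigma(\mathbf H)$.

**Proposition 4.1.** *Let $x\in J_\sigma$.*

*(i) $0<I(x)<\infty$. For $x$ near $\lambda_\sigma$, $I(x)\le CK|x-\lambda_\sigma|^{3/2}$, where $C$ and the neighborhood depend only on $c$.*

*(ii) In the complex model, $\limsup n^{-1}\log\mathrm P(\sigma\lambda^\sigma\ge\sigma x)\le-I(x)$. In the real model the same holds with $I(x)/2$.*

*(iii) In the complex model, $\liminf n^{-1}\log\mathrm P(\sigma\lambda^\sigma\ge\sigma x-\varepsilon)\ge-I(x)$ for every $\varepsilon>0$.*

### 4.1. Properties of the rate

We have $\mathcal S_x(t\mathbf I)=Ks_x(t)$, where
$$s_x'(t)=\sigma x-h(t),\qquad h(t)=\frac1t+\frac\sigma{1-\sigma ct}.$$
The Marčenko–Pastur equation says that $h(m)=\sigma x$ for $m=m(x)$. Hence $m\mathbf I$ is a critical point of $\mathcal S_x$. Since $m$ decreases with $\sigma x$, we have $h'(m)<0$.

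For Hermitian $B$ with associated function $q_B$, the Cauchy–Schwarz inequality gives $K\int q_B^2\le\operatorname{tr}B^2$. The second derivative of $\mathcal S_x$ in direction $B$ is therefore
$$\frac{\operatorname{tr}B^2}{m^2}-\frac{cK\int q_B^2}{(1-\sigma cm)^2}\ge-h'(m)\operatorname{tr}B^2 .$$
So $I(x)>0$.

The ray $\{t\mathbf I:t\ge m\}$ leaves every $\mathcal D$, so $I(x)\le K\int(\sigma x-h(t))_+dt<\infty$. The only critical point of $h$ in its domain is a nondegenerate minimum with value $\sigma\lambda_\sigma$. This proves (i).

Differentiating in $x$ and letting $\sigma x\to\infty$, we also obtain
$$K\int\log|x-\lambda|\,d\mu_c(\lambda)=\mathcal S_x(m(x)\mathbf I)-K\qquad\text{whenever }\sigma x>\sigma\lambda_\sigma .\tag{4.1}$$

### 4.2. The upper bound

Identify $\phi\in\mathbb C^{nK}$ with an $n\times K$ matrix, and let $Q(\phi)$ be $n^{-1}$ times the Gram matrix of its columns. Let $d\phi$ be Lebesgue measure divided by $\pi^{nK}$. By the Wishart density formula, its image under $Q(\cdot)$ is
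$$e^{nK+o(n)}(\det Q)^{n-K}dQ.\tag{4.2}$$
If $Q(\phi)=Q$, then $y_k^*\phi\, p(k/N)$ has variance $nKq(k/N)$. Thus, uniformly on compact subsets of $\mathcal Q$,
$$\mathrm Ee^{\sigma\langle\phi,\mathbf H\phi\rangle}=\prod_{k=0}^{N-1}\Bigl(1-\sigma\frac{nK}Nq(k/N)\Bigr)^{-1}=\exp\Bigl(-\frac{nK}c\int\log(1-\sigma cq)+o(n)\Bigr).\tag{4.3}$$

Fix $\mathcal D$, and let $\mathcal A$ be the closed $\eta$-neighborhood of $\partial\mathcal D$, with $\eta$ small. Define
$$Z=\int_{Q(\phi)\in\mathcal A}e^{-\sigma\langle\phi,(x-\mathbf H)\phi\rangle}d\phi .$$
By (4.2) and (4.3),
$$\mathrm EZ\le\exp\bigl(n(K-\min_{\mathcal A}\mathcal S_x)+o(n)\bigr).\tag{4.4}$$

We show that an outlier makes $Z$ large. Let $f(\lambda)=1/\max(\sigma(x-\lambda),\eta)$. By Lemma 3.3 and (4.1), outside an event of probability $e^{-n^2/C}$,
$$\|n^{-1}\operatorname{tr}_nf(\mathbf H)-m\mathbf I\|\le\eta,\qquad n^{-1}\log\det f(\mathbf H)\ge K-\mathcal S_x(m\mathbf I)-\eta .$$
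Suppose that these inequalities hold and that $\sigma\lambda^\sigma\ge\sigma x$. Let $v$ be a unit eigenvector for $\lambda^\sigma$.

Take a complex Gaussian vector $\phi_0$ in $v^\perp$ with covariance $f(\mathbf H)|_{v^\perp}$. The mean of $Q(\phi_0)$ is within $\eta+o(1)$ of $m\mathbf I$, and its entries have variance $O(1/n)$. So $Q(\phi_0)\in\mathcal D$ with probability at least $1/2$.

For such $\phi_0$, there is $t=O(\sqrt n)$ with $Q(\phi_0+tv)\in\partial\mathcal D$. Then $Q(\phi_0+t'v)\in\mathcal A$ for all complex $t'$ with $|t'-t|\le1$. At these points the integrand of $Z$ is at least $\exp(-\langle\phi_0,f(\mathbf H)^{-1}\phi_0\rangle)$, because moving along $v$ does not decrease it. Integrating gives
$$Z\ge\frac\eta2\det f(\mathbf H)\ge\frac\eta2\exp\bigl(n(K-\mathcal S_x(m\mathbf I)-\eta)\bigr).$$
Apply Markov's inequality with (4.4), let $\eta\to0$, and optimize over $\mathcal D$. This proves (ii) for the complex model.

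For the real model, use real $\phi$, Lebesgue measure divided by $(2\pi)^{nK/2}$, and the integrand $e^{-\sigma\langle\phi,(x-\mathbf H)\phi\rangle/2}$. The terms $k$ and $-k$ coincide, so the product in (4.3) is replaced by its square root. The exponential rate in (4.2) and the power of $\det f(\mathbf H)$ are halved as well. Since real symmetric matrices are Hermitian, the same argument gives the rate $I(x)/2$.

### 4.3. The lower bound

For $Q\in\mathcal Q$, choose $\phi$ continuously with $Q(\phi)=Q$. Let $\mathrm P_Q$ have density proportional to $e^{\sigma\langle\phi,\mathbf H\phi\rangle}$. Under $\mathrm P_Q$ the $y_k$ remain independent and Gaussian. Only the variance of $y_k$ in direction $\phi\, p(k/N)$ changes, and it becomes the $k$th factor in (4.3).

The following facts hold uniformly for $Q$ in compact sets. Under the natural coupling, $\mathbf H$ changes by a matrix of rank at most $2K^2$, and $y$ changes by $O_P(\sqrt n)$ in Euclidean norm. Hence the LSD is still $\mu_c$, and $\|\mathbf H\|$ is bounded in probability. By Lemmas 2.1 and 3.1(iii), $\lambda^\sigma$ concentrates around
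$$\psi_n(Q)=\bigl(\mathrm E_Q\sqrt{\lambda^\sigma}\bigr)^2,$$
which is continuous in $Q$. The same coupling, together with (i), (ii) and Lemma 3.3, shows that $\limsup_n|\psi_n(t\mathbf I)-\lambda_\sigma|\to0$ as $t\to0$.

Fix $z\in J_\sigma$ with $\sigma x-\varepsilon<\sigma z<\sigma x$. Suppose that $Q_n$ stays in a compact set, that $\psi_n(Q_n)=z$, and that $x_n$ is bounded with $\sigma x_n\ge\sigma x$. We claim that, for every small $\eta>0$,
$$n^{-1}\log\mathrm P(|\lambda^\sigma-z|<\eta)\ge-\bigl[\mathcal S_{x_n}(Q_n)-\mathcal S_{x_n}(m(x_n)\mathbf I)\bigr]-o(1).\tag{4.5}$$

Let $\Omega$ be the event that $|\lambda^\sigma-z|<\eta$, $\|\mathbf H\|\le C$, and
$$n^{-1}\log\det\sigma(x_n-\mathbf H)\ge\mathcal S_{x_n}(m(x_n)\mathbf I)-K-o(1).$$
By (4.1), the constant and the error can be chosen so that $\mathrm P_{Q_n}(\Omega)\ge1/2$.

Both $\Omega$ and $\mathrm P$ are invariant under the unitary group of $\mathbb C^n$. In computing $\mathrm P_{Q_n}(\Omega)$, we may therefore average the density over the orbit $\{\phi:Q(\phi)=Q_n\}$. On $\Omega$, the orbit average of $e^{-\sigma\langle\phi,(x_n-\mathbf H)\phi\rangle}$ changes by a factor $e^{o(n)}$ when $Q_n$ moves by $O(1/n)$. The integral of this function over all $\phi$ is $1/\det\sigma(x_n-\mathbf H)$. By (4.2), the orbit average is at most
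$$\frac{e^{-nK+o(n)}}{(\det Q_n)^n\det\sigma(x_n-\mathbf H)} .$$
After normalization by (4.3), the averaged density on $\Omega$ is at most
$$\exp\bigl(n[\mathcal S_{x_n}(Q_n)-\mathcal S_{x_n}(m(x_n)\mathbf I)]+o(n)\bigr).$$
This proves (4.5).

Next, $\sigma\psi_n(m(x)\mathbf I)<\sigma z$ for large $n$. Otherwise, along a subsequence, continuity gives $t_n\le m(x)$, bounded away from zero, with $\psi_n(t_n\mathbf I)=z$. Write $t_n=m(x_n)$ with $\sigma x_n\ge\sigma x$. The bracket in (4.5) then vanishes, contradicting (i) and (ii).

Now take $d>I(x)$. Let $\mathcal C$ be the component of $\{\mathcal S_x<\mathcal S_x(m\mathbf I)+d\}$ that contains $m\mathbf I$. It is not relatively compact in $\mathcal Q$, since otherwise the choice $\mathcal D=\mathcal C$ would give $I(x)\ge d$. Also, $\mathcal S_x\to\infty$ if $\det Q\to0$ while $q$ stays bounded and $\sigma cq$ stays away from $1$. Thus $\mathcal C$ contains a sequence with $\max cq\to1$ if $\sigma=+$, and a sequence with $\int q\to\infty$ if $\sigma=-$.

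By the law of large numbers, under $\mathrm P_Q$,
$$\frac{\langle\phi,\mathbf H\phi\rangle}{\langle\phi,\phi\rangle}\ \longrightarrow\ \frac{\int q/(1-\sigma cq)}{\int q}.$$
For $\sigma=-$, this limit tends to $0$ along the sequence. For $\sigma=+$, it tends to infinity, because $1-cq$ is a trigonometric polynomial with bounded second derivative whose minimum tends to $0$.

Some $Q'\in\mathcal C$ therefore satisfies $\sigma\psi_n(Q')>\sigma z$ for large $n$. On a fixed path in $\mathcal C$ from $m\mathbf I$ to $Q'$ there is a point $Q_n$ with $\psi_n(Q_n)=z$. Apply (4.5) with $x_n=x$, and let $d\downarrow I(x)$. This proves (iii). ∎

## 5. Limits of the extreme eigenvalues when $b<\infty$

We prove Theorem 1.1. By Lemma 3.2, it suffices to consider a real circular model $\mathbf H$ with $nL/N\to c$. Here $n,L\to\infty$, and both $L$ and $N$ equal $e^{(b+o(1))n}$.

By Lemma 3.1, we can choose $A$ so that $\mathrm P(\nu>A)\le e^{-(b+1)n}$ for large $n$, both in this model and in every model with a fixed number of lags. Lemma 3.1(ii) and Proposition 4.1(iii) then bound $\Lambda_K^+(b)$ uniformly in $K$. Take $x_0=\sup_K\Lambda_K^+(b)+2$, let $C_0$ be given by Lemma 3.4, and fix a small $\varepsilon$ and any $K\ge8\varepsilon^{-6/5}$.

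### 5.1. No eigenvalue lies beyond the limit

Use $\mathbf H$ as the source and a model with $K$ lags as the target. Let $x\in[0,x_0]$ satisfy $\sigma x>\sigma\Lambda_K^\sigma(b)+C_0\varepsilon$. Lemma 3.4(ii), (iii) and Proposition 4.1(i), (ii) give $\eta>0$ such that
$$\mathrm P(\mathcal B_a(x))\le\begin{cases}e^{-(b+\eta)n}&\text{for ordinary windows},\\ e^{-\eta n}&\text{for special windows}.\end{cases}\tag{5.1}$$
These bounds do not depend on the size of the source. There are $N$ windows, of which $O(n)$ are special. By Lemma 3.4(i), $\mathrm P(\sigma\lambda^\sigma(\mathbf H)\ge\sigma x)\to0$.

### 5.2. The limit is attained

Now use the complex model with $K$ lags as the source and $\mathbf H$ as the target. Let $x\in[0,x_0]$ satisfy $\sigma x<\sigma\Lambda_K^\sigma(b)$.

The source has $\sigma\lambda^\sigma\ge\sigma x$ with probability at least $e^{-(b+o(1))n}$. This follows from Proposition 4.1(iii), or from Lemma 3.3 if $\Lambda_K^\sigma(b)=\lambda_\sigma$. The source has $O(n)$ windows, so $\mathrm P(\mathcal B_0(x))\ge e^{-(b+o(1))n}$.

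The interval $(0,L/2)$ contains $e^{(b+o(1))n}$ disjoint intervals of length $2\ell$. Their events $\mathcal B'$ are independent, so at least one occurs with probability $e^{-o(n)}$. Since $\mathrm P(\nu>A)\le e^{-n}$,
$$\mathrm P\bigl(\sigma\lambda^\sigma(\mathbf H)\ge\sigma x-C_0\varepsilon\bigr)\ge e^{-o(n)}.$$
By Lemmas 2.1 and 3.1(iii), every fixed deviation of $\lambda^\sigma(\mathbf H)^{1/2}$ from its mean is exponentially unlikely in $n$. Hence $\sigma\lambda^\sigma(\mathbf H)\ge\sigma x-C_0\varepsilon-o_P(1)$.

### 5.3. Identification of the threshold

We have shown that
$$|\lambda^\sigma(\mathbf H)-\Lambda_K^\sigma(b)|\le C_0\varepsilon+o_P(1)\qquad\text{for every }K\ge8\varepsilon^{-6/5}.$$
Every $b\in[0,\infty)$ is realized by some sequence of models. So $\Lambda_K^\sigma(b)$ is a Cauchy sequence, and its limit $\Lambda^\sigma(b)$ is the limit of $\lambda^\sigma(\mathbf H)$.

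If $b=0$, Proposition 4.1(i) gives $\Lambda_K^\sigma(0)=\lambda_\sigma$. If $b>0$, take $K=\lceil8\varepsilon^{-6/5}\rceil$ and $x=\lambda_\sigma+2\sigma C_0\varepsilon$. For small $\varepsilon$ we have $I_K^\sigma(x)\le C\varepsilon^{3/10}\le b$. Therefore $\sigma\Lambda^\sigma(b)\ge\sigma\lambda_\sigma+C_0\varepsilon$. Theorem 1.1 is proved. ∎

We also record that $s\mapsto\Lambda^+(s^2)^{1/2}$ is convex. In the complex model with $K$ lags, $\lambda_1^{1/2}$ is a convex function of $y$. By Lemma 2.2,
$$g_n(t)=(2n)^{-1/2}\,\Phi^{-1}\bigl(\mathrm P(\lambda_1^{1/2}\le t)\bigr)$$
is concave. If $t_i>\Lambda_K^+(s_i^2)^{1/2}$ for $i=1,2$, then $\liminf g_n(t_i)>s_i$ by Proposition 4.1(ii). The same inequality holds for convex combinations $t$ and $s$ with equal weights for the two. Proposition 4.1(iii) then gives $\Lambda_K^+(s^2)^{1/2}\le t$. Let $K\to\infty$.

Consequently $\Lambda^+$ is differentiable outside a countable set. Since $\Lambda^+(b)>\Lambda^+(0)$, its derivative is positive at every $b>0$ where it exists.

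## 6. Tail estimates when $b=\infty$

Let $\varsigma^2=\max_{|w|=1}\operatorname{Var}\langle w,X^\circ w\rangle$. For the stacked matrix and $w=Pw=(v,u)$, this variance equals $(2N/T)\sum_k|v(k)|^2|u(k)|^2$. For the Toeplitz matrix it equals $(N/T)\sum_k|w(k)|^4$. Parseval's identity gives $\varsigma^2=\beta_T/2$ in the first case. With the Cauchy–Schwarz inequality it gives $\varsigma^2=\beta_T$ in the second. Put
$$t_*=\varsigma\sqrt{2\log T}.$$
Then $t_*\to\infty$ and $nt_*^2\asymp\log T$.

For $\theta>0$, call cell $j$ and its frequencies *$\theta$-heavy* if $C_1\nu_j>\theta t_*$. By Lemma 3.1(i), this has probability at most $T^{-\kappa}$ for some $\kappa=\kappa(\theta)\in(0,1)$. By (3.3), $\|X_B\|\le\theta t_*$ if $B$ has no such frequency.

**Lemma 6.1.** *For every arc $B$ and fixed $\alpha\in[1/2,2]$,*
$$\mathrm P(\lambda_1(X_B^\circ)>\sqrt\alpha\,t_*)\le|B|T^{-\alpha+o(1)},$$
$$\mathrm P(\lambda_2(X_B^\circ)>\sqrt\alpha\,t_*)\le\bigl(|B|^2T^{-2\alpha}+|B|T^{-4\alpha/3}\bigr)T^{o(1)}.$$

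*Proof.* For any set $\mathcal K$, $\lambda_1(X^\circ_{\mathcal K})$ is a $\varsigma$-Lipschitz function of the underlying standard Gaussian variables. We first show that $\frac12(\lambda_1+\lambda_2)(X^\circ_{\mathcal K})$ is $\frac{\sqrt3}2\varsigma$-Lipschitz.

Let $w_1,w_2$ be orthonormal. Put $Z_{ij}=\langle w_i,X^\circ w_j\rangle$ and $s^2=\operatorname{Var}\frac12(Z_{11}+Z_{22})$. Applying the definition of $\varsigma$ to $(w_1\pm w_2)/\sqrt2$ and $(w_1\pm iw_2)/\sqrt2$ gives
$$\mathrm E|Z_{12}|^2\le2(\varsigma^2-s^2).$$
On the other hand,
$$\mathrm E|Z_{12}|^2\ge\operatorname{Cov}(Z_{11},Z_{22})\ge2s^2-\varsigma^2.$$
The first inequality holds at each frequency. It is an identity in the Toeplitz case. For $Pw_i=(v_i,u_i)$ it follows from $|v_1|^2|u_2|^2+|u_1|^2|v_2|^2\ge2|v_1||u_1||v_2||u_2|$. Hence $s^2\le3\varsigma^2/4$. Restricting to $\mathcal K$ only lowers variances, so Ky Fan's maximum principle proves the claim.

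Fix $\theta$. By a union bound there is $r=r(\theta)$ such that the following hold outside an event of probability $T^{-10}$: $\|D\|\le\log T$, and any $T^{\kappa/2}$ consecutive cells include at most $r$ heavy ones.

Link heavy cells whose distance is at most $R_0=\log^{10}T$. This divides the heavy frequencies in $B$ into clusters of at most $r$ cells each. Let $\Pi$ be the projection on these frequencies. Write $\Pi P\Pi=P_0+E$, where $P_0$ is block diagonal over the clusters. By (3.2) and Schur's test,
$$\|E\|\le Cr\bigl(R_0^{-1}+T^{-\kappa/2}\log T\bigr).$$

The matrices $P\Pi D\Pi P$ and $(\Pi P\Pi)^{1/2}D(\Pi P\Pi)^{1/2}$ have the same nonzero eigenvalues. Replacing $\Pi P\Pi$ by $P_0$ changes the latter by at most $2\|D\|\|E\|^{1/2}=o(1)$ in norm. The resulting matrix has the same nonzero eigenvalues as the direct sum of the $X^\circ_{\mathcal K}$ over the clusters $\mathcal K$. The remaining frequencies contribute at most $\theta t_*$.

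Put $t=(\sqrt\alpha-2\theta)t_*$. The first event in the lemma forces $\lambda_1(X^\circ_{\mathcal K})>t$ for some cluster. The second forces this for two disjoint clusters, or else $\lambda_2(X^\circ_{\mathcal K})>t$ for one.

At most $|B|T^{o(1)}$ sets can occur as clusters. For each such set, $\mathrm E\|X^\circ_{\mathcal K}\|\le Cr=o(t_*)$ by (3.3). Lemma 2.1 gives
$$\mathrm P(\lambda_1(X^\circ_{\mathcal K})>t)\le T^{-(\sqrt\alpha-2\theta)^2+o(1)},\qquad
\mathrm P(\lambda_2(X^\circ_{\mathcal K})>t)\le T^{-\frac43(\sqrt\alpha-2\theta)^2+o(1)}.$$
Disjoint sets give independent matrices. Take a union bound and let $\theta\to0$. ∎

**Lemma 6.2.** $\lambda_1(X^\circ)\ge(1-o_P(1))t_*$.

*Proof.* Let $w=Pw$ attain $\varsigma^2$, and let $w_a=w(\cdot-a)$ for $a\in\mathbb Z_N$. The variables $Z_a=\langle w_a,X^\circ w_a\rangle$ form a stationary Gaussian sequence, and
$$\sum_a|\operatorname{Cov}(Z_0,Z_a)|\le C\sum_{a,k}|w(k)|^2|w(k-a)|^2=C.$$
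So each $Z_a$ has correlation above $\varepsilon$ with only $O(n/\varepsilon)$ others. A greedy choice gives $T^{1-o(1)}$ of them with pairwise correlations at most $\varepsilon$. Apply Lemma 2.3 and let $\varepsilon\to0$. ∎

## 7. Completing the proof

### 7.1. Three properties common to both regimes

If $b=\infty$, keep $t_*$ as above and put $\tau(\alpha)=\sqrt\alpha$. If $b\in(0,\infty)$ is a point of differentiability of $\Lambda^+$, put
$$t_*=\Lambda^+(b)^{1/2},\qquad \tau(\alpha)=\Lambda^+(\alpha b)^{1/2}/t_*.$$
In both cases $\tau(1)=1$ and $\tau'(1)>0$. We claim:

* **(F1)** Lemma 3.5 applies with some $\kappa$ and with $\limsup t_0/t_*<1$.
* **(F2)** For $\alpha$ near $1$, $\eta>0$ and every arc $B$,
$$\mathrm P\bigl(\lambda_1(X_B^\circ)>(\tau(\alpha)+\eta)t_*\bigr)\le|B|T^{-\alpha+o(1)}.$$
* **(F3)** One of $\lambda_1(X)$ and $\lambda_1(X^\circ)$ is at least $(1-o_P(1))t_*$.

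For $b=\infty$ these follow from Section 6, with $\theta=1/2$ in (F1).

For $b<\infty$, (F3) is Theorem 1.1. Note also that $\|X_B\|^2\le(N/T)\lambda^+(\mathbf H(y1_B))$. Suppose that $\|X_B\|^2\ge xN/T$ with $x>1$. By Lemma 3.4(i), inequality (3.1) holds for $y1_B$ in some window. That window must meet $B$, and $\mathcal B_a(x)$ holds for $y$ as well, since $\mathcal E_y\ge\mathcal E_{y1_B}$.

At most $|B|+O(n)$ windows meet $B$, and for $X^\circ$ they are all ordinary. So (F2) follows from (5.1) with $\alpha b$ in place of $b$ and $\varepsilon$ small.

For (F1), fix $x\in(\lambda_+,\Lambda^+(b))$ and let $t_0^2=xN/T$. Call a frequency heavy if it lies in a window where $\mathcal B_a(x)$ occurs. By (5.1) with $0$ in place of $b$, this has probability at most $Cne^{-\eta n}\le T^{-\kappa}$.

### 7.2. The tail of one block

Let $\zeta=\kappa/4$ and $M=\lfloor T^\zeta\rfloor$. In $\{0<k<N/2\}$ take $M$ consecutive arcs $B_1,\dots,B_M$ of the same, maximal length. Partition $\mathbb Z_N$ into these arcs, their mirror images, and $O(M)$ single points.

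With probability tending to one, none of the single points is heavy, so their blocks in $\widetilde X$ have norm at most $t_0$. The blocks $\widetilde X_j=1_{B_j}X_{B_j}1_{B_j}$ are i.i.d. By (3.2), the block of $-B_j$ is the complex conjugate of $\widetilde X_j$ and has the same eigenvalues. For $X^\circ$, all $2M$ blocks are i.i.d. up to a relabeling of coordinates.

Let $F$ be the distribution function of $\lambda_1(\widetilde X_1)$. By Lemma 2.2,
$$g(u)=\frac{\Phi^{-1}(F(ut_*))}{\sqrt{2\log T}}$$
is concave. It is finite, hence continuous, for $u>0$. Choose $u_T$ with $1-F(u_Tt_*)=1/M$. Then $g(u_T)\to\sqrt\zeta$.

Since $\widetilde X_1$ is a compression of $X_{B_1}$, (F2) gives
$$\liminf_{T\to\infty} g(\tau(\alpha)+\eta)\ge\sqrt{\zeta+\alpha-1}\qquad\text{for }\alpha\text{ near }1.\tag{7.1}$$
Taking $\alpha\downarrow1$ shows that $\limsup u_T\le1$. By (F3) and Lemma 3.5, $F((1-\eta)t_*)^{2M}\to0$ for every small $\eta>0$. Hence $u_T\to1$.

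By concavity, the quotient $(g(u)-g(u_T))/(u-u_T)$ decreases in $u$. Let $u_T'\to1$ with $u_T'\ne u_T$. Compare the quotient at $u_T'$ with those at $\tau(1\pm h)+\eta$, use (7.1), and let $\eta\to0$. All limit points of the quotient at $u_T'$ then lie between
$$\frac{\sqrt{\zeta+h}-\sqrt\zeta}{\tau(1+h)-1}\qquad\text{and}\qquad\frac{\sqrt\zeta-\sqrt{\zeta-h}}{1-\tau(1-h)} .$$
As $h\to0$, both bounds tend to $1/(2\sqrt\zeta\,\tau'(1))$.

Put $d_T=u_Tt_*$ and $s_T=\tau'(1)t_*/\log T$. We have shown that, for fixed $x$,
$$\Phi^{-1}(F(d_T+xs_T))=\Phi^{-1}(1-1/M)+\frac{x+o(1)}{\sqrt{2\log M}} .$$
Mills' ratio gives
$$M\bigl(1-F(d_T+xs_T)\bigr)\to e^{-x}.$$
Therefore the points $(\lambda_1(\widetilde X_j)-d_T)/s_T$, $j\le M$, listed in decreasing order, converge in finite-dimensional distributions to $G_1,G_2,\dots$.

### 7.3. Conclusion

The error in Lemma 3.5 is $o(s_T)$, so $(\lambda_1(X)-d_T)/s_T\to G_1$ in distribution. Recall that $\lambda_i(\mathbf S)=\lambda_i(X)^2$. For $\mathbf S$ the centering is thus $a_T=d_T^2$, and the scale is $2t_*s_T$. When $b<\infty$,
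$$2t_*s_T=\frac{b\,(\Lambda^+)'(b)}{\log T}\sim\frac{(\Lambda^+)'(b)}n .$$
This proves Theorem 1.2(i).

Let $b=\infty$, and take $\alpha<1$ close to $1$. By Lemma 6.1,
$$M\,\mathrm P\bigl(\lambda_2(\widetilde X_1)>\sqrt\alpha\,t_*\bigr)\le T^{2-2\alpha-\zeta+o(1)}+T^{1-4\alpha/3+o(1)}\to0.$$
So, with probability tending to one, the $2r$ largest eigenvalues of $\widetilde X$ are the $r$ largest of the $\lambda_1(\widetilde X_j)$, each taken twice. Lemma 3.5 carries their limit law over to $X$.

For $\mathbf S$, the scale is $2t_*s_T=2\varsigma^2=\beta_T$, and $d_T^2\sim\beta_T\log T$. For $\mathbf A$, the scale is $s_T=\sqrt{\beta_T/(2\log T)}$, and $d_T\sim\sqrt{2\beta_T\log T}$. Theorems 1.2(ii) and 1.3 follow. ∎

## Appendix A: Justification of the Gaussian replacement

We use Lindeberg's method with a smoothed maximum, as in Chatterjee (2006) and Sen and Virág (2013). Let $Y$ be one of $\mathbf A$, the Hermitian dilation of $\mathbf W$, or $(\mathbf S+\mathbf I)^{-1}$. With respect to any one variable,
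$$\|\partial^jY\|\le CT^{-j/2},\qquad j=1,2,3.$$
Indeed, $\sqrt T\,\partial\mathbf W$ is a partial permutation matrix, and $\|\partial\mathbf A\|\le2T^{-1/2}$. Also $i(\mathbf S+\mathbf I)^{-1}$ is a block of the resolvent of the dilation at $i$.

Let $Y^{[j]}$ be the additive action of $Y$ on the $j$th exterior power. It is linear in $Y$, and its largest eigenvalue is $\lambda_1(Y)+\dots+\lambda_j(Y)$. With $p=\log^3T$, put
$$\Psi_j=p^{-1}\log\operatorname{tr}\exp(pY^{[j]}),\qquad\Psi_0=0.$$
For fixed $j$, we have $\Psi_j-\Psi_{j-1}=\lambda_j(Y)+O(\log^{-2}T)$. Duhamel's formula and Hölder's inequality for traces give $|\partial^l\Psi_j|\le Cp^2T^{-l/2}$ for $l=1,2,3$.

Let $h:\mathbb R^r\to\mathbb R$ be bounded with three bounded derivatives. Let $0<\gamma_T\le C\log T$, and let $a_T$ be arbitrary. Expand
$$h\bigl((\gamma_T(\Psi_j-\Psi_{j-1}-a_T))_{j\le r}\bigr)$$
to second order in one variable $\xi$. The remainder is at most
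$$(\log T)^C\min\bigl(|\xi|^2T^{-1},\,|\xi|^3T^{-3/2}\bigr)\le(\log T)^C|\xi|^{2+\delta}T^{-1-\delta/2}.$$
Replacing the $O(nT)$ variables one at a time by Gaussian ones changes the expectation by $O(nT^{-\delta/2}\log^CT)$. This tends to zero by (c). All the scalings used above for the eigenvalues of $Y$ are $O(\log T)$, so the three theorems reduce to the Gaussian case.

## Appendix B: Proofs of the lemmas in Section 3

### B.1. Proof of Lemma 3.1

Part (i) is the standard norm bound for a Gaussian matrix with $n$ rows and at most $\rho+1$ columns. In the real model, first split the cell at the frequencies $0$ and $N/2$.

For (ii), write $w(\omega)=w(j)+\int_j^\omega\dot w$ on cell $j$. By Minkowski's inequality, the square root of the contribution of this cell to $\mathcal E_y(w)$ is at most
$$\nu_j\Bigl(|w(j)|+\int_j^{j+1}|\dot w|\Bigr)\le C\nu_j\|w\|_{H^1[j,j+1]}.$$
Square and sum over $j$. For $u\in\mathcal P_L$, use $\|\dot u\|\le2\pi\|u\|$.

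Part (iii) follows from $\sup_\omega|u(\omega)|\le\|u\|$ for $u\in\mathcal P_L$. ∎

### B.2. Proof of Lemma 3.2

Here $L/T\to0$. By Lemma 3.1, all the matrices below have norms bounded in probability. If $N_1$ is the least even integer with $N_1\ge T+L-1$, then $T\mathbf S\le N_1\mathbf H_1$. This gives the upper bound.

For the lower bound, choose an even $N_0=T-\Delta$ with $L\ll\Delta\ll T$. Choose a smooth function $\theta$, supported in $[0,T]$ and equal to $1$ on $[\Delta,N_0]$, such that
$$\theta(t)^2+\theta(t+N_0)^2=1\qquad(0\le t\le\Delta).$$
Take its two transitions to be fixed shapes rescaled by $\Delta$. The vectors
$$\tilde{\mathbf e}_t=\sum_{s\equiv t\ (\mathrm{mod}\ N_0)}\theta(s)\mathbf e_s$$
are independent standard Gaussian vectors for $t\in\mathbb Z_{N_0}$. Let $\mathbf H_0$ be their circular model.

For a unit vector $(u_j)$, put $z_t=\sum_j\mathbf e_{t+j}'u_j$ for $1\le t\le T$, and define $\tilde z_t$ similarly. Then
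$$\tilde z_t=\sum_{s\equiv t}\theta(s)z_s+\sum_{s\equiv t}d_s,\qquad d_s=\sum_j\bigl(\theta(s+j)-\theta(s)\bigr)\mathbf e_{s+j}'u_j\quad(-L<s\le T),$$
where the data are extended independently to the left. The first sum is a contraction applied to $z$.

Write $\theta(s+j)-\theta(s)=\int\hat\theta(\alpha)e^{i\alpha s}(e^{i\alpha j}-1)\,d\alpha$. This shows that entrywise multiplication by these numbers has norm at most $L\int|\alpha\hat\theta(\alpha)|\,d\alpha\le CL/\Delta$. Hence $\|\tilde z\|\le\|z\|+o_P(\sqrt T)$ uniformly in $u$. Take the maximum or the minimum over $u$. ∎

### B.3. Proof of Lemma 3.3

Write $\mathbf H=\sum_ka_ka_k^*$ with $a_k=N^{-1/2}\bar p(k/N)\otimes y_k$. Put $G=n^{-1}\operatorname{tr}_n(z-\mathbf H)^{-1}$ for $\Im z$ large. Removing $a_k$ changes $G$ by $O(1/n)$. The quadratic form of the remaining resolvent at $a_k$ equals $cK^{-1}\bar p^*G\bar p+o(1)$ in $L^2$, with $p=p(k/N)$. In the real model one removes $a_k$ and $a_{-k}$ together, and their mixed form tends to zero. The usual Sherman–Morrison computation gives
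$$G=\Bigl(z-\int_0^1\frac{pp^*}{1-cK^{-1}p^*Gp}\,d\vartheta\Bigr)^{-1}+o_P(1).$$
For large $\Im z$ the right-hand map is a contraction, and its fixed point is $\mathbf I_K\int(z-\lambda)^{-1}d\mu_c(\lambda)$. Since $\mathrm E\operatorname{tr}\mathbf H=nK$, the expectations of $n^{-1}\operatorname{tr}_nf(\mathbf H)$ converge as claimed.

Lipschitz functions of Hermitian matrices are Lipschitz in the Hilbert–Schmidt norm. Apply this to the dilation of the matrix with columns $a_k$. It shows that each entry of $n^{-1}\operatorname{tr}_nf(\mathbf H)$ is $O(1/n)$-Lipschitz in $y$. Lemma 2.1 finishes the proof. ∎

### B.4. Proof of Lemma 3.4

(i) Let $u\in\mathcal P_L$ be an extreme eigenvector. Fix a real $\chi_0\in C_c^\infty(1/4,3/4)$ with $\int\chi_0^2=1$. Put $\chi=\ell^{-1/2}\chi_0(\cdot/\ell)$ and $w_a=\chi(\cdot-a)u$. Summing over the $N$ windows gives
$$\sum_a\mathcal E_y(w_a)=(1+o(1))\rho\,\mathcal E_y(u),\qquad\sum_a\|w_a\|^2=(1+o(1))\rho\|u\|^2,\qquad\sum_a\|\dot w_a\|^2\le C\rho\|u\|^2.$$
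Parseval's identity in $a$ gives
$$\sum_a|\hat w_a(s)|^2=N\sum_j|u_j|^2|\hat\chi(s-j/L)|^2 .$$

The Fourier coefficients of $Rw_a$ are multiples of $\hat w_a(\gamma j'/L'-\varepsilon/2)$ with $j'\notin[0,L')$. These arguments lie at distance at least $\varepsilon/2$ from $[0,1]$, and their spacing is at most $\varepsilon$. Since $|\hat\chi(s)|^2\le C\ell(\ell|s|)^{-21}$,
$$\sum_a\|Rw_a\|_{H^1}^2\le C(\ell\varepsilon)^{-20}\rho\|u\|^2=C\varepsilon^4\rho\|u\|^2.$$
The left sides of (3.1) therefore sum to at least $(\varepsilon-o(1))\rho\|u\|^2$, and the right sides to at most $C\varepsilon^2\rho\|u\|^2$. So (3.1) holds for some $a$.

(ii) By translation, take $a=0$. Let $\iota(k)$ be $\gamma\rho'k/\rho$ rounded toward zero. This map is odd, and it is injective for large $n$. Couple the models by $y'_{\iota(k)}=y_k$ for $k$ in the window. Let the other target vectors on the support of $w^\sharp$ be independent of these. Suppose that $w$ satisfies (3.1). It can be chosen measurably from a countable dense family.

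Write $\mathcal E_{y'}(w^\sharp)=E_1+E_2$, where $E_1$ collects the coupled frequencies. The sample points of $w$ in $E_1$ differ from those in $\mathcal E_y(w)$ by at most $1/\rho$. If $\nu(y')\le A$, then $|y'_k|^2\le\rho'A^2$, and so
$$\Bigl|\sqrt{\rho'E_1/\rho}-\sqrt{\mathcal E_y(w)}\Bigr|=o(1)\|\dot w\| .$$
Also $\mathcal E_{y'}(Rw)\le CA^2\|Rw\|_{H^1}^2$ by Lemma 3.1. We test $\mathbf H(y')$ with
$$u'=w^\sharp-Rw\in\mathcal P_{L'},\qquad \|u'\|^2=\gamma\|w\|^2-\|Rw\|^2.$$

If $\sigma=+$, then for small $\varepsilon$,
$$\mathcal E_{y'}(u')\ge(1-3\varepsilon)\mathcal E_y(w)-CA^2\varepsilon^{-1}\|Rw\|_{H^1}^2-o(1)\|\dot w\|^2>(1-3\varepsilon)(x-\varepsilon)\|w\|^2,$$
where the last step uses (3.1). This proves the claim.

If $\sigma=-$, then (3.1) gives $\|Rw\|\le C\varepsilon\|w\|$ and $\|\dot w\|\le C\varepsilon^{-1}\|w\|$. Hence $\|u'\|\ge\|w\|$. In the same way as above,
$$\mathcal E_{y'}(u')\le(1+3\varepsilon)(x+\varepsilon)\|w\|^2+2E_2 .$$
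Given the coupled vectors, the mean of $E_2$ is the difference of two Riemann sums, and equals $(\gamma-1+o(1))\|w\|^2$. So $E_2\le4\varepsilon\|w\|^2$ with conditional probability at least $1/2$. Include this requirement in $\mathcal B'$.

The event $\mathcal B'$ involves only the dilated window, which may be translated into the prescribed interval.

(iii) A shift by $N/2$ preserves the real model, so we may assume that the window contains $0$. Set $y'_{\iota(k)}=y_k$ for $|k|\le2\ell\rho$. Since $\iota$ is odd, this respects the conjugation symmetry. The remaining frequencies on the support of $w^\sharp$, and their mirror images, lie outside the range of $\iota$. Their vectors are therefore independent of the coupled ones, and the proof of (ii) applies. ∎

### B.5. Proof of Lemma 3.5

Let $\widetilde P=\bigoplus_B1_BP1_B$, so that $\widetilde X=\widetilde PD\widetilde P$. Let $\Pi$ be the projection on the heavy frequencies. Let $d_k$ be $1$ plus the distance from $k$ to the nearest endpoint of an arc. Then
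$$\mathrm E\sum_{k\text{ heavy}}d_k^{-1}\le CT^{-3\kappa/4}\log T .$$
So with probability tending to one this sum is at most $T^{-\kappa/2}$, and also $\|D\|\le\log T$. We work on that event.

Let $m\sim(\log\log T)^2$ be an odd integer. Let $U$ be a product of at most $3m$ factors, each equal to $P$ or diagonal in the frequencies with norm at most $\log T$. The convolution of $(1+|k|)^{-1}$ with itself is at most $C(1+|k|)^{-1}\log T$. Since $(C\log T)^{6m}=T^{o(1)}$, (3.2) gives
$$\|U(l,k)\|\le\frac{T^{o(1)}}{1+|l-k|} .$$

The $l$th block column of $P-\widetilde P$ has norm at most $Cd_l^{-1/2}$. Split the $k$th block column of $U$ at $|l-k|=d_k/2$. The near part has $\ell^1$ norm $T^{o(1)}$ and is supported where $d_l\ge d_k/2$. The far part has $\ell^2$ norm at most $T^{o(1)}d_k^{-1/2}$. Summing over the heavy columns gives
$$\|(P-\widetilde P)U\Pi\|^2\le T^{o(1)}\sum_{k\text{ heavy}}d_k^{-1}\le T^{-\kappa/2+o(1)}.$$
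By telescoping, replacing every $P$ by $\widetilde P$ changes $U\Pi$ by at most $T^{-\kappa/4+o(1)}$ in norm. The same is true of $\Pi U$.

Let $X_0=PD(1-\Pi)P$. In the identity
$$X^m-X_0^m=\sum_{j=0}^{m-1}X_0^j\,PD\Pi P\,X^{m-1-j},$$
every term contains $\Pi$. So the right side changes by $o(1)$ when $P$ is replaced by $\widetilde P$. By hypothesis, $X_0$ and its counterpart with $\widetilde P$ have norm at most $t_0$. Consequently $\|X^m-\widetilde X^m\|\le3t_0^m$.

Since $m$ is odd, Weyl's inequality gives $|\lambda_i(X)^m-\lambda_i(\widetilde X)^m|\le3t_0^m$. If one of the two eigenvalues exceeds $(1+\eta)t_0$, then both are positive, and they differ by at most
$$3t_0(1+\eta)^{1-m}\le(\log T)^{-2}. \qquad∎$$
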